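# An explicit threshold for Shelah's eventual categoricity conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $K$ be an abstract elementary class (AEC) and let $\chi=\mathrm{LS}(K)$. Put $h(\kappa)=\beth_{(2^\kappa)^+}$, and define
$$H_0=\chi,\qquad H_{\alpha+1}=h(H_\alpha),\qquad H_\delta=\sup_{\alpha<\delta}H_\alpha\quad(\delta\text{ a limit}).$$
Thus $H_\omega$ is the first fixed point of the beth function above $\chi$.

**Theorem (ZFC).** *Suppose that $K$ is categorical in some $\lambda\ge H_4$.*

*(a) $K$ is categorical in every cardinal $\ge H_{H_{\omega+2}}$.*

*(b) If $\lambda\ge H_{\omega+1}$, then $K$ is categorical in every cardinal $\ge\lambda$.*

*(c) The models with cardinalities in these ranges have the amalgamation property.*

So $H_{H_{\omega+2}}$ is an explicit threshold for Shelah's eventual categoricity conjecture. Part (c) gives Grossberg's amalgamation conjecture [G, 2.3] with explicit bounds. Nothing is assumed about amalgamation, tameness, maximal models, cardinal arithmetic or the cofinality of $\lambda$.

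**Previous results.** Shelah developed good frames [S04, S09] to transfer categoricity, using the weak GCH and hypotheses in $\omega$ successive cardinals. Transfer from one arbitrary cardinal, with stated bounds, was later proved for universal classes [V17], above a strongly compact cardinal [SV], and for classes with amalgamation under the weak GCH [SV, V19]. The strongest general result is in a 2026 preprint of OpenAI.

**Fact 1.1** [O1]. *An AEC categorical in unboundedly many cardinals is categorical in all sufficiently large cardinals.*

By Replacement, this implies that a threshold exists. It gives no bound on the threshold, and [O1] leaves that as a further question. In particular, it says nothing about a class known to be categorical in one specified cardinal. Shelah had proposed the threshold $H_1$, and Espíndola [E] announced a proof, but [O2] gives a counterexample under CH.

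We use Fact 1.1 only in Lemma 10.1, to obtain two consecutive categoricity cardinals above $H_\omega$. Sections 2–9 are independent of it. They show that categoricity in one $\lambda\ge H_4$ implies categoricity in a proper class of cardinals. The other results we use are Shelah's presentation theorem, Morley's omitting types theorem, the Erdős–Rado theorem and standard facts on closed unbounded sets. We do not claim that our bounds are optimal, and we do not settle the conjectured bound $\beth_{\omega_1}$ for $L_{\omega_1,\omega}$.

**Method.** We construct an Ehrenfeucht–Mostowski functor whose models do not depend on the order of their generators (§3). Call these models *free*. We develop an independence theory for the functors themselves, where no amalgamation hypothesis is needed (§§4–7), and transfer it to free models of all sizes $\ge H_\omega$ (§8). We then show that large models contain many free submodels (§9) and are themselves free (§10).

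Several ideas are borrowed.

- Purity adapts the "nice" extensions of Kolman and Shelah [KS].
- Correcting one face at a time is Moore's argument for simplicial groups; compare [BHHKK].
- Trading cardinality for dimension comes from [S83].
- Domination and orthogonality follow [S04].
- The use of minimal types and Vaughtian pairs follows [GV].

From now on $K$ is categorical in $\lambda\ge H_4$, and $\mu=H_\omega$.

## 2. Blueprints

A *blueprint* $D$ is a functor from linear orders to $K$ of the following form. There is a set of *terms* of finite arities, not all zero. The universe of $D(X)$ consists of the formal expressions $t(\bar u)$, where $\bar u$ is an increasing tuple from $X$, called the *support*. Order embeddings act by substitution and give $K$-embeddings. The size $|D|$ is $\chi$ plus the number of terms.

An embedding of blueprints is a natural $K$-embedding. It preserves supports, so it is given by an arity-preserving injection on terms. Unions of chains of blueprints are blueprints.

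A *pattern* is defined in the same way, with values in linear orders. It may have several variables, and it may be constant. An *operation* is a one-variable pattern $\Theta$ with a distinguished unary term identifying $X$ with a suborder of $\Theta(X)$. The composite $D\Theta$ then extends $D$. For a linear order $Z$, write $D[Z](X)=D(Z+X)$.

A set of terms is *full of size $\kappa$* if it has exactly $\kappa$ terms of each arity. *Enriching* means composing with a full operation of size $\kappa$. It adds a full set of terms to any nonconstant pattern of size $\le\kappa$.

**Stretching.** Let $\mathfrak A$ be a Skolemized structure in a vocabulary of size $\kappa\ge\chi$, and let $I\subseteq\mathfrak A$ be well ordered, of size $\ge h(\kappa)$. Morley's theorem gives an Ehrenfeucht–Mostowski functor in which the hull of any finitely many indiscernibles embeds elementarily in $\mathfrak A$, the indiscernibles going to an increasing tuple from $I$. Every element of the model on $\mathbb Q$ has a least support. We take one term for each $\mathrm{Aut}(\mathbb Q)$-orbit, so that expressions are unique.

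We always include in $\mathfrak A$ the functions that the presentation theorem provides for the models under discussion. This *stretching* then has the following effects.

- $I$ becomes an operation, and other linear orders become patterns.
- Models in $K$ become blueprints, unless they stay constant, and $K$-embeddings become natural embeddings.
- If $|D|\le\kappa$, then $D(J)$ becomes $D\Psi$, where $\Psi$ is the stretch of $J$.

Stretching *over* a set means naming its elements.

Stretching an isomorphism $D(\lambda)\cong E(\lambda)$ gives:

**(2.1)** If $D,E$ have size $\le\kappa<H_3$, then $D\Theta\cong E\Psi$ for an operation $\Theta$ and a pattern $\Psi$ of size $\le\kappa$.

## 3. Forgetting the order

**Proposition 3.1.** *There is a blueprint $F$ of size $\chi$ with the following property. Let $\pi$ be any arity-preserving bijection between the terms of one-variable patterns $\Psi,\Psi'$. There is an isomorphism $F\Psi\to F\Psi'$ that maps $F(u)$ onto $F(\pi u)$ for each finite $u\subseteq\Psi(X)$, and is induced by $\pi$ on $F(u)$ whenever $\pi$ is increasing on $u$.*

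In particular, every permutation of a linear order $X$ lifts to an automorphism of $F(X)$. The lift fixes $F(Z)$ pointwise if the permutation fixes $Z$ pointwise. We call any use of the proposition *moving generators*.

Fix a blueprint $E$ of size $\chi$ and a $\lambda^+$-saturated dense order $Q$. In this section $2^\chi\le\theta<H_1$. A partial map of $E(Q)$ of size $\le\theta$ is *$\theta$-elementary* if it preserves $L_{\infty,\theta^+}$-formulas. Such a map extends $\theta$-elementarily to any $\theta$ further elements. Isomorphisms between suborders of size $\le\theta$ induce such maps. We therefore regard orders of size $\le\theta$ as embedded in $Q$ in any way. Any $\theta^+$-saturated dense order gives the same notion.

Suppose that linear orders $I,I'$ meet in the common suborder $Z$. An amalgam on $I\cup I'$ is *simple* if there is a finite bound on the number of alternations between $I\setminus Z$ and $I'\setminus Z$ within a cut of $Z$.

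**Lemma 3.2.** *If $|I|,|I'|\le\theta$, the identity of $E(I)\cup E(I')$ is $\theta$-elementary between any two simple amalgams.*

*Proof.* The amalgams are connected by finitely many moves and their inverses, where a move carries, in some cuts, a block of $I\setminus Z$ across the next block of $I'\setminus Z$. Put all unmoved points into $Z$. We may then assume that $Y=I\setminus Z$ precedes $Y'=I'\setminus Z$ in each cut in the first amalgam, and follows it in the second.

Suppose the two types differ. Let $\nu=2^\theta$, and let $L$ be a dense order of size $\nu^+$ with a dense subset of size $\nu$. In each cut of $Z$, arrange copies $Y_\xi,Y'_\xi$ $(\xi\in L)$ in the order of $\xi$. The tuples $E(Z\cup Y_\xi)$ then have $\nu^+$ types over a set of size $\nu$. Here a type over a set means the family of $L_{\infty,\theta^+}$-types over its subsets of size $\le\theta$. The configuration lies in a $\theta^+$-saturated order $Q_1$ of size $<H_1$.

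Let $Q_0$ be $\theta^+$-saturated of size $\nu$. The sum $J_i$ of $\lambda+1$ copies of $Q_i$ is $\theta^+$-saturated, and $E(J_0)\cong E(J_1)$ by categoricity. A union of $\nu$ blocks of $J_0$ determines only $\nu$ cuts realized in $J_0$. So $\theta$-tuples in $E(J_0)$ have at most $\nu^\theta=\nu$ types over any set of size $\nu$, a contradiction. ∎

For $\bar X=(X_1,X_2,X_3)$, let $\bar X+_ic$ be the result of appending a point $c$ to $X_i$. For a three-variable pattern $\Psi$, put $\Psi^i(\bar X)=\Psi(\bar X+_ic)$.

**Lemma 3.3.** *There is a pattern $\Psi\supseteq X_1+X_2+X_3$ of size $\chi$ such that $E\Psi^1$, $E\Psi^2$ and $E\Psi^3$ are naturally isomorphic over $E\Psi$.*

*Proof.* We build $\Psi$ and two isomorphisms by a back-and-forth of length $\omega$. At each stage, the pattern and the partial maps have size $\le\chi$ and bounded arity.

Let $\Xi,\Xi'$ extend $\Psi$, and let $g$ be a natural partial map from $E\Xi$ to $E\Xi'$. Call $g$ *$\theta$-generic over $\Psi$* if, for all well-orders $\bar X$ and linear orders $P\supseteq\Psi(\bar X)$ of size $\le\theta$, the map $g\cup\mathrm{id}_{E(P)}$ is $\theta$-elementary from $E(P\cup\Xi(\bar X))$ to $E(P\cup\Xi'(\bar X))$. The unions are simple amalgams over $\Psi(\bar X)$, and by Lemma 3.2 their choice is irrelevant. *Generic* means $\theta$-generic for every $\theta$. The empty map is generic.

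Given a generic $g$ from $E\Psi^i$ to $E\Psi^j$ and $m<\omega$, we extend $g$ to all terms of $E\Psi^i$ of arity $\le m$. This enlarges $\Psi$, and we must keep both maps under construction generic.

*Step 1: extending the map.* Fix $\theta$. Let $\theta_1=\beth_\omega(\theta)$ and $\bar W=(\theta_1,\theta_1,\theta_1)$. Let $P\supseteq\Psi(\bar W)$ be $\theta_1^+$-saturated, of size $2^{\theta_1}$. Extend $g\cup\mathrm{id}_{E(P)}$ to a $2^{\theta_1}$-elementary map defined on $E\Psi^i(\bar W)$.

Fix an integer larger than twice every arity involved. Color each subset of $\theta_1$ of that size by the following data for elements with arguments in the subset: the terms of the images of elements of arity $\le m$, and the joint order type of their supports and the points of $\Psi^j$. There are at most $2^\chi$ colors. By Erdős–Rado there is a homogeneous set of order type $\theta^+$. Letting the three variables range over successive intervals of this set, we obtain a pattern $\Xi\supseteq\Psi^j$ of bounded arity and a natural extension $g'$ of $g$ with values in $E\Xi$.

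We check that $g'$ is $\theta$-generic. Given $\bar X$ and $P'\supseteq\Psi(\bar X)$, embed $X_1+X_2+X_3$ among the limit points of the homogeneous set. Each cut of $\Psi(\bar X)$ contains $\theta_1^+$ disjoint intervals of $P$. Choose one whose convex hull, in both source and target, misses the at most $\theta_1$ points of $\Psi^i(\bar W)$, $\Psi^j(\bar W)$ and the new supports. Embed the corresponding part of $P'$ in it. Both amalgams are now simple, as required.

There are at most $2^\chi$ possibilities for $(\Xi,g')$, and $\operatorname{cf}H_1>2^\chi$. So one possibility works for every $\theta$.

*Step 2: enlarging the pattern.* We define $\Psi'\supseteq\Psi$ with $\Xi\subseteq\Psi'^j$. It suffices to define it invariantly on $\bar X=(\mathbb Q,\mathbb Q,\mathbb Q)$.

For $y\in X_j$, let $\Psi_y$ be the part of $\Psi(\bar X)$ whose $X_j$-arguments are all $\le y$. Attach to it a copy $\Xi_y$ of $\Xi$, with $y$ in the role of $c$. For a new point $p\in\Xi_y$, let $\gamma(p)$ be the initial segment of $\Psi(\bar X)$ generated by $\{z\in\Psi_y:z<p\}$. Put $p$ in the cut $\gamma(p)$. Order new points in the same cut first by $y$, and then as in $\Xi_y$. This defines $\Psi'$.

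To check genericity, let $\bar X$ be well ordered and $P\supseteq\Psi'(\bar X)$. Form $\bar X^+$ by inserting $\omega$ points before each point and at the end of each $X_k$. Amalgamate $P$ with $\Psi'(\bar X^++_ic+_jc)$ over $\Psi'(\bar X)$, putting $P$ on the left in each cut. Let $Z=\Psi(\bar X^+)$.

It suffices to show that $P\cup Z$ is simply amalgamated over $Z$ with both $Z\cup\Psi^i(\bar X)$ and $Z\cup\Xi(\bar X)$, for then the old genericity applies to $\bar X^+$ and $P\cup Z$. If $q\notin P$ lies below $p\in P$, some point of $\Psi'(\bar X)$ lies in $(q,p]$. So we need only consider points $p,p'\in\Psi'(\bar X)$.

If $p<q<p'$ with $q\in\Psi^i(\bar X)$, replace $c$ in $q$ by a point of $X_i^+$ above $X_i$. This gives a point of $Z$ between $p$ and $p'$, which bounds the alternations for $\Psi^i$. The same argument covers both ends of the other map under construction.

If $q<p$ with $q\in\Xi(\bar X)\setminus\Psi(\bar X)$ and $p$ new, then $p\in\Xi_y$ for some $y<c$. By the definition of the order, $q\le z<p$ for some $z\in\Psi_y$. The arguments of $z$ can be taken in $\bar X^+$. This bounds the alternations for $\Xi$. ∎

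*Proof of Proposition 3.1.* Put $F(X)=E\Psi(X,\emptyset,\emptyset)$, with $\Psi$ from Lemma 3.3. For a bijection $\pi:u\to u'$ of finite orders, a *lift* is an isomorphism $F[u]\to F[u']$ that maps $F[v]$ onto $F[\pi v]$ for all $v\subseteq u$. Lemma 3.3 moves a last point from one of three stacks to another. Such moves realize every permutation, so lifts exist.

We claim that compatible lifts on the proper subsets of $u$ extend to a lift on $u$. Composing with a lift, we may assume $\pi=\mathrm{id}$. Treat the points $i\in u$ in turn. Suppose the given map is the identity on $F[u\setminus\{k\}]$ for each $k$ already treated, and let $f$ be its restriction to $F[u\setminus\{i\}]$.

After conjugating by a lift, assume that $i$ is the first point of $u$. Substituting $X+\{i\}$ for $X$ in $f$ gives a lift on $u$. It extends $f$ and is the identity on the faces already treated. Compose with its inverse and continue. At the end the map is the identity on every face, which proves the claim.

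Now let $\pi:\Psi\to\Psi'$ be as in the proposition. By induction on $|u|$, choose compatible lifts for all finite $u\subseteq\Psi(\mathbb Q)$, using the induced map whenever $\pi$ is increasing on $u$. The choices can be made $\mathrm{Aut}(\mathbb Q)$-equivariant, since the stabilizer of $u$ fixes $u$ and $\pi u$ pointwise. Evaluate the lifts at $X=\emptyset$ and take their union. ∎

## 4. Purity

An inclusion $D\subseteq D'$ is *pure* if $D'$ embeds over $D$ in some $D\Theta$. By stretching, it is equivalent that $D'(I)$ embeds over $D(I)$ in some $D(J)$ with $J\supseteq I$, where $I=h(|D'|)$. In particular, $\Theta$ can be chosen of size $\le|D'|$. The following facts are immediate.

- Pure inclusions compose.
- If $D\subseteq D'\subseteq D''$ and $D$ is pure in $D''$, then it is pure in $D'$.
- A pure extension of $D$ amalgamates with any extension $D''$ of $D$, inside some $D''\Theta$.

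**Lemma 4.1.** *If $\chi\le\nu\le|D|<H_3$, then club many subblueprints of $D$ of size $\nu$ are pure in $D$.*

*Proof.* By (2.1), $D\Theta\cong F\Psi$. For club many $D_0$, this restricts to $D_0\Theta_0\cong F\Psi_0$ with $\Psi_0$ nonconstant. Moving generators embeds $F\Psi(I)$ over $F\Psi_0(I)$ in $F\Psi_0(I+Y)$, for large $Y$. So both inclusions $D_0\subseteq D_0\Theta_0\subseteq D\Theta$ are pure. ∎

**Proposition 4.2.** *Every inclusion $S\subseteq S'$ of blueprints of size $<H_1$ is pure.*

*Proof.* Let $\rho=h(|S'|)$ and $\nu=2^\rho$, so that $h(\nu)<H_3$. Call $D$ of size $\nu$ *tight* if $D[\zeta]$ is pure in $D'[\zeta]$ for all ordinals $\zeta<\rho^+$ and all $D'\supseteq D$ of size $<H_3$. By Lemma 4.1, a failure of tightness has a witness $D'$ of size $\nu$.

*Claim 1. If $D$ is tight, every extension $D'$ of $D[1]$ of size $\nu$ is pure.*

Put $\theta=h(\nu)$. Construct a continuous chain $(D_\alpha)_{\alpha\le\theta}$ with $D_0=D$. Let $D_{\alpha+1}$ be an amalgam of $D_\alpha[1]$ and $D'$ over $D[1]$, which exists by tightness. Name the new constant point $\alpha$.

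Then $D_\theta(\emptyset)$ contains $D(\theta)$. For each $\alpha$, it also contains a copy of $D'((\alpha,\theta))$ over $D([\alpha,\theta))$. Stretching along $\theta$ gives $D''\supseteq D$ and an embedding of $D'$ in $D''[1]$ over $D[1]$. Tightness proves the claim.

A *problem* over $D$ is a pair $A\le_KB$ with $A\le_KD(\emptyset)$ and $|B|\le\rho$. It is *solved* in $D'\supseteq D$ if $B$ embeds over $A$ in $D'(\emptyset)$. Up to isomorphism there are at most $\nu$ problems over a blueprint of size $\nu$.

We can therefore build a continuous chain $(E_\alpha)_{\alpha<\nu^+}$ of blueprints of size $\nu$, with union $E_*$, such that $E_{\alpha+1}$:

- contains $E_\alpha[1]$, with the new point named $\alpha$;
- contains a witness if $E_\alpha$ is not tight;
- solves every problem over $E_\alpha$ that is solved in some extension of $E_{\alpha+1}$.

By Lemma 4.1, applied to each $E_*[\zeta]$, there is a club $C$ of $\alpha$ for which $E_\alpha$ is tight. Enumerate $C$ continuously as $(z_i)$ and put $D=E_{z_0}$. Using the points $z_i$ for $i<\zeta$, we have $D[\zeta]\subseteq E_{z_\zeta}$.

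*Claim 2. For $\zeta<\rho^+$, $D[\zeta]$ is pure in $E_*$.*

We construct increasing patterns $\Theta_i(X)\supseteq i+X$ and increasing embeddings $E_{z_i}\to D\Theta_i$ over $D[i]$. At a successor, substitution gives $E_{z_i}[1]\to(D\Theta_i)[1]$, and Claim 1 embeds $E_{z_{i+1}}$ in some $E_{z_i}[1]\Theta$. At limits take unions. Since $E_{z_\zeta}$ is pure in $E_*$, it remains to show that $D[\zeta]$ is pure in $D\Theta_\zeta$.

Let $I=h(\nu)$. Let $\Theta$ insert a copy of $\Theta_\zeta(I)$ before each point and at the end. As $\zeta+I$ is well ordered, $\Theta_\zeta(I)$ embeds over it in $\Theta(\zeta+I)$. By tightness, $D[\zeta]$ is pure in $(D\Theta)[\zeta]$. The test for purity now proves the claim.

Let $\sigma$ be the ordinal $\lambda\cdot\rho^+$, and identify $S(\lambda)$ with $D(\sigma)$ by categoricity. Put $A=S(\rho)$ and $B=S'(\rho)$. Then $A\le_KD(Z)$ for a bounded $Z\subseteq\sigma$ of some order type $\zeta<\rho^+$. Stretch over $Z$ and $\rho$, along the points above $Z$. We obtain
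$$D[\zeta]\subseteq D\Psi_1=S\Psi_2\subseteq S'\Psi_2,\qquad \rho\subseteq\Psi_2(\emptyset).$$
By Claim 2, $S'\Psi_2$ amalgamates with $E_*$ over $D[\zeta]$. So $(A,B)$ is solved in $E_*$. By Claim 2 again, $B$ embeds over $A$ in some $D(Z+Y)$, and $D(Z+Y)\le_KS(\Psi_2(Y))$. This is the test for purity of $S\subseteq S'$. ∎

## 5. Free cubes

We use two settings in parallel.

- **Setting B.** *Generators* are the terms of a pattern $X$. The structure $F(X)$ is a blueprint, whose terms we call its elements. Sizes are $\ge\chi$.
- **Setting M.** Generators are the points of a linear order $X$, and $F(X)\in K$. "Full of size $\kappa$" simply means "of size $\kappa$". Sizes are $\ge\mu$.

In both settings, each element involves finitely many generators.

Partition $X$ into *cells* $X^u$ $(u\subseteq n)$, each full of size $\kappa$. Expand $F(X)$ by predicates for its *faces* $C_i=F(\bigcup_{u\not\ni i}X^u)$, for $i<n$. An *$n$-cube* of size $\kappa$ is a structure isomorphic to this one, and such an isomorphism is a *presentation*. By Proposition 3.1, $n$-cubes of the same size are isomorphic. An inclusion of cubes is a $K$-embedding with the induced faces. A $0$-cube in Setting M is a *free model*.

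**Proposition 5.1.** *Let $C,C'$ be $n$-cubes of the same size and let $S\subseteq n$. Any isomorphisms $f_i:C_i\to C'_i$ $(i\in S)$ that respect all predicates and agree on intersections extend to an isomorphism $C\to C'$.*

In Setting M we need a lemma. *Small* means of size $<\mu$. In this section, $a\equiv b$ means that some isomorphism of the ambient structures carries $a$ to $b$.

**Lemma 5.2.** *Let $C$ have size $\mu$, let $A=\bigcup_{i\in S}C_i$, and let $C^-$ be $C$ without the predicates indexed by $S$. Let $f$ map a subset of a structure $N\cong C^-$ onto $A$. Suppose that $b,b'$ are small and $(c,b)\equiv(fc,b')$ for every small $c\subseteq\operatorname{dom}f$. Then for each small $d\subseteq N$ there is $d'\subseteq C^-$ such that $(c,b,d)\equiv(fc,b',d')$ for every such $c$.*

*Proof.* Put $\kappa=|b|+|d|+\chi$ and $\theta=h(\kappa)<\mu$.

First, suppose that $\kappa$-tuples $e,e'$ are conjugate in $C^-$ over every subset of $A$ of size $\theta$. We show that they are conjugate over every small subset of $A$. Let $Z$ contain their generators, with $|Z|\le\kappa$. Let $W\supseteq Z$ meet each cell in $\theta$ points. Choose an automorphism $g$ that fixes $F(W)\cap A$ pointwise and has $ge=e'$.

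Stretch $(C,W,g)$ over $Z$, together with bijections between the cells of $W$, and evaluate at $\mu$. We obtain the same configuration, with every cell of $W$ now of size $\mu$. Moving generators over $Z$ carries any given small subset of $A$ into the set fixed by $g$. This proves the assertion.

It therefore suffices, for each $\theta'\in[\theta,\mu)$, to find a $d'$ that works for all $c$ of size $\le\theta'$. By the assertion, the solution for $\theta$ then works for all small $c$.

Take an elementary submodel $\mathfrak B$ of a large $H(\xi)$, of size $2^{\theta'}$, closed under $\theta'$-sequences and containing all the data. By hypothesis there is a $d'$ that works for $c=\operatorname{dom}f\cap\mathfrak B$. Move each generator of $d'$ that lies outside $\mathfrak B$, say in the cell $X^u$, to an unused generator in $\mathfrak B\cap X^{u\cup S}$. This automorphism of $C^-$ fixes $A\cap\mathfrak B$ and $b'$. Now $d'\in\mathfrak B$, so by elementarity it works for every $c$ of size $\le\theta'$. ∎

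*Proof of Proposition 5.1.* We may assume $C=C'$. Let $\kappa$ be its size.

*Setting B.* Treat the $i\in S$ in turn, assuming that the maps on the faces already treated are identities. Moving generators identifies $C$ with $C_i[\kappa]$ over $C_i$, and identifies each other face $C_k$ with $(C_i\cap C_k)[\kappa]$. So $f_i[\kappa]$ is an automorphism of $C$ that extends $f_i$ and is the identity on the faces already treated. Compose with its inverse and continue.

*Setting M, $\kappa=\mu$.* Choose $j\in S$. By induction on $|S|$, we may assume $f_i=\mathrm{id}$ for $i\ne j$. Let $f=\bigcup f_i$, and let $c\subseteq A$ be small.

Move each generator of $c$ that lies in a cell $X^u$ with $j\in u$ to a fresh generator in $X^{u\setminus\{j\}}$. Fix the other generators of $c$ and $fc$. The resulting automorphism $\pi$ of $C^-$ maps $c$ into $C_j$ and satisfies $\pi fc=f_j\pi c$. Over any small subset, $C_j$ is isomorphic to $C^-$. Hence $c\equiv\pi c\equiv f_j\pi c\equiv fc$ in $C^-$.

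Since $\operatorname{cf}\mu=\omega$, Lemma 5.2 gives a back-and-forth that extends $f$ to an automorphism of $C^-$. It preserves the faces in $S$ because it extends $f$.

*Setting M, $\kappa>\mu$.* Use induction on $\kappa$, for all $n$ at once. Write $C$ as the union of a continuous chain of smaller subcubes $C^\alpha=F(X_\alpha)$, closed under $f^{\pm1}$, where each step adds $|X_\alpha|$ generators to every cell. Then $C^{\alpha+1}$, with $C^\alpha$ as an additional face, is an $(n+1)$-cube. So we can extend $f$ one step at a time. ∎

Write $M\lhd N$, and say that $N$ is *free over* $M$, if there is a presentation $N=F(X)$ with $M=F(Y)$ such that, in each cell, $Y$ is full of size $|M|$ and $X\setminus Y$ is full of size $|N|$. Write $M\preceq N$ if $M\subseteq N$ and some cube is free over both.

A *free square* $(M;N_1,N_2;P)$ has a presentation with $M=F(Y)$ and $N_i=F(Y\cup Y_i)$, where $Y,Y_1,Y_2$ are disjoint. In each cell, $Y$, $Y_i$ and the remaining generators must be full of sizes $|M|$, $|N_i|$ and $|P|=\max_i|N_i|$ respectively.

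An $(n+1)$-cube is the same thing as a pair $M\lhd N$ of $n$-cubes of equal size. A free extension of such a pair is a free square.

**Lemma 5.3.**

*(a) Isomorphisms extend to free extensions of equal size. Compatible isomorphisms on the sides $N_1,N_2$ of free squares extend to the tops.*

*(b) A continuous $\lhd$-chain has a simultaneous presentation, so its union is free over all earlier members. For a continuous chain of free squares $(M_i;N_i,M_{i+1};N_{i+1})$, we have $M_\delta\lhd N_\delta$ at limits.*

*(c) If $M\preceq N\lhd P$, then $M\lhd P$. The relation $\preceq$ is transitive. If $M\subseteq N$ and $M,N\preceq P$, then $M\preceq N$. If $M\preceq N$ and $|M|<|N|$, then $M\lhd N$.*

*(d) Suppose every inclusion $M\subseteq N$ of $0$-cubes of size $\kappa$ can be continued to $N\subseteq M'$ with $M\lhd M'$ and $|M'|=\kappa$. Then $M\preceq N$ for every such inclusion.*

*Proof.* For equal sizes, (a) is Proposition 5.1. A general free extension is the union of a chain of free extensions of equal sizes. For a square with $|N_1|=|M|$, filter $N_2$ in this way, using sets closed for both presentations, and extend one step at a time. For a general square with $|N_1|\le|N_2|$, filter $N_1$ and use the case just proved. Part (b) follows from (a) by induction along the chain.

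For (c), shrink a common free extension of $M$ and $N$ to size $|N|$, by closing under both presentations. Enlarge it freely to size $|P|$ and apply (a). The next two assertions follow by taking a free extension of the largest cube. For the last, put $M$ inside some $N_0\lhd N$ of size $|M|$.

For (d), build $M\subseteq N\subseteq M'\subseteq N'\subseteq\cdots$, with each term free over the term two places earlier. The union is free over both $M$ and $N$. ∎

Our next goal is the following smoothness property.

**Sm$(n,\kappa)$.** If $(M_i)_{i\le\delta}$ is a continuous $\lhd$-chain of $n$-cubes, $\delta$ is a limit, $|N|\le\kappa$, and $M_i\preceq N$ for all $i<\delta$, then $M_\delta\preceq N$.

**Thickening (Setting B).** Let $(M_i)_{i<\delta}$ be a continuous chain of cubes with $M_i\preceq M_{i+1}$. Let $M_\delta$ be its union, and let $\kappa\ge|M_\delta|+|\delta|$. Put $Z_i=\kappa\cdot(1+i)$. Then $(M_i[Z_i])_{i\le\delta}$ is a continuous $\lhd$-chain of size $\kappa$, so $M_\delta[Z_\delta]$ is a cube. If $M_i\preceq N$, then $M_i[Z_i]\preceq N[Z_\delta]$.

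Consequently it suffices to check Sm when all sizes are equal. Moreover, Sm extends to continuous $\preceq$-chains whose union is a cube.

Proposition 4.2, enrichment and Lemma 5.3(d) now give:

**(5.4)** In Setting B, every inclusion of $0$-cubes of the same size $\kappa<\chi^{+\omega}$ satisfies $\preceq$. In particular, Sm$(0,\kappa)$ holds for these $\kappa$.

## 6. Independence

Fix a setting, an integer $n$, and an $n$-cube $\mathfrak C$ whose size is a limit cardinal above the base cardinal $\chi$ or $\mu$. Assume Sm$(n,\kappa)$ for all $\kappa<|\mathfrak C|$.

All sets will have size $<|\mathfrak C|$. A *model* is such a set $M$ with $M\lhd\mathfrak C$. Isomorphisms of models extend to automorphisms of $\mathfrak C$. The union of a continuous $\lhd$-chain of models is a model, provided its size is $<|\mathfrak C|$. Write $A\equiv_BA'$ for conjugacy over $B$.

Define $A\downarrow_MB$ to mean that, in some presentation of $M\lhd\mathfrak C$, no generator outside $M$ occurs in both $A$ and $B$. This relation is invariant, symmetric and monotone. It implies $A\cap B\subseteq M$, and $B$ can always be enlarged to a model containing $M$.

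**(I1)** *Every type over $M$ has exactly one extension over $MB$ that is independent from $B$.*

Existence follows by moving generators. For uniqueness, suppose $A\equiv_MA'$, with both independent from $B$. Choose witnessing free squares of equal sizes, whose sides are free over models containing $MA$, $MA'$ or $MB$, as appropriate. Any two models have a common free extension. So by Lemma 5.3(a), the first sides are isomorphic over $M$ by a map sending $A$ to $A'$, and the second sides are isomorphic over $MB$. Extend to the tops.

**(I2)** *If $M\subseteq N$, then $A\downarrow_MNB$ if and only if $A\downarrow_MN$ and $A\downarrow_NB$. In Setting M we assert this only when $M\lhd N$, or when $A$ is finite and $|N|>\mu$.*

By (I1), it suffices to find $A'\equiv_MA$ with $A'\downarrow_MNB$ and $A'\downarrow_NB$. If $M\lhd N$, use a simultaneous presentation. In Setting B, take $P\supseteq B$ free over $M$ and $N$, embed a large $P[Z]$ over $P$ as a model, and choose $A'\subseteq M[Z]$. In the remaining case, choose $M_0\lhd M$ of size $\mu$ with $A\downarrow_{M_0}M$. Then $M_0\lhd N$, and the assertion follows from the free case.

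**(I3)** *If $(M_i)_{i\le\delta}$ is a continuous $\lhd$-chain and $|A|<\operatorname{cf}\delta$, then $A\downarrow_{M_i}M_\delta$ for some $i<\delta$.*

Use a simultaneous presentation. With (I2), it follows that for finite $A$ the condition $A\downarrow_MM_i$ passes to limits.

**(I4)** *If $A\downarrow_MB$ and $AB\downarrow_MC$, then $A\downarrow_MBC$.*

By (I1), we may take the generators of $C$ to be fresh in a presentation witnessing $A\downarrow_MB$.

**(I5)** *Suppose $M\lhd N_1,N_2$ and $N_1\downarrow_MN_2$. If $P$ has size $\max_i|N_i|$ and is free over a model containing $N_1N_2$, then $(M;N_1,N_2;P)$ is a free square. Hence, in Setting B, an inclusion $(M\lhd N)\subseteq(M'\lhd N')$ of $(n+1)$-cubes made of models satisfies $\preceq$ if and only if $N\downarrow_MM'$.*

By (I1), some model completes the square. Take a common free extension of it and the given model, and apply Lemma 5.3(a). For the second assertion, if $N\downarrow_MM'$, then (I2) and the first assertion show that any free extension of $(M'\lhd N')$ is free over $(M\lhd N)$. The converse is immediate.

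**(I6)** *If $M_\alpha\subseteq N_\alpha$ $(\alpha<\kappa^+)$ are continuous $\lhd$-chains of models of size $\kappa$, then $N_\alpha\downarrow_{M_\alpha}M_{\alpha+1}$ for club many $\alpha$.*

Choose a presentation of $\bigcup M_\alpha\lhd\mathfrak C$ and close under generators.

**Determined pairs.** In Setting B, consider pairs $M\subseteq N$ of models of a fixed size $\kappa$. A larger pair $(M',N')$ is a *weak extension* if $s\downarrow_MM'$ for every finite $s\subseteq N$. The pair $(M,N)$ is *determined* if this always implies $N\downarrow_MM'$.

Weak extensions compose, and they are preserved at limits of $\lhd$-chains. Build a continuous chain of weak extensions of length $\kappa^+$, $\lhd$-increasing in both coordinates, adding a witness whenever the current pair is not determined. By (I6), club many of its pairs are determined. So every pair has a determined weak extension that is free over it in both coordinates.

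The same argument works with the single requirement $a\downarrow_MM'$, for a fixed finite $a\subseteq N$. It also works in Setting M. In the next two lemmas, assume $|M|>\mu$ in that setting.

**Lemma 6.1.** *For finite $a$, there is a model $N\supseteq Ma$ of size $|M|$ that is* dominated *by $a$ over $M$: for $|B|\le|M|$, $a\downarrow_MB$ implies $N\downarrow_MB$.*

*Proof.* The argument above gives this over some $M'\rhd M$ with $a\downarrow_MM'$. Choose $M_0\lhd M$ of the same size with $a\downarrow_{M_0}M$. An automorphism over $M_0$ maps $M'$ onto $M$. By (I1), it can be chosen to fix $a$. ∎

A set is *independent over $M$* if each member is independent over $M$ from any finitely many others. By (I4), if $J$ is independent and $b\downarrow_Ms$ for all finite $s\subseteq J$, then $J\cup\{b\}$ is independent.

**Lemma 6.2.** *Let $(a_\xi)$ and $(a'_\xi)$ be independent sequences over $M$ of the same length $\le|M|$, with $a_\xi\equiv_Ma'_\xi$ for all $\xi$. Then the two sequences are conjugate over $M$.*

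*Proof.* We build continuous $\lhd$-chains $R_\xi,R'_\xi$ starting at $M$, and increasing isomorphisms $R_\xi\to R'_\xi$ that send $a_\eta$ to $a'_\eta$ for $\eta<\xi$. We require $s\downarrow_MR_\xi$ for each finite set $s$ of the remaining $a$'s, and likewise on the primed side.

By (I1), the isomorphism extends to an automorphism sending $a_\xi$ to $a'_\xi$. Take $R$ dominated by $a_\xi$ over $R_\xi$, and let $R'$ be its image. For a finite set $s$ of later elements, (I4) and (I2) give $s\downarrow_{R_\xi}a_\xi$, and hence $s\downarrow_MR$. The same holds for $R'$. Extend $R$ and $R'$ freely, independently from the respective sequences. At limits use (I3). ∎

## 7. Smoothness in every dimension

**Proposition 7.1.** *In Setting B, Sm$(n,\kappa)$ holds for all $n$ and all $\kappa<\chi^{+\omega}$.*

The case $n=0$ is (5.4). Assume the proposition for $n$, and apply §6 with $|\mathfrak C|=\chi^{+\omega}$. Fix $\kappa$. All pairs will have size $\kappa$.

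Call a weak extension $(M',N')$ of $(M,N)$ *universal* if $M\lhd M'$, $N\lhd N'$, and it is a weak extension of a pair $(M_1,N_1)$ such that $M\lhd M_1$, $N\downarrow_MM_1$, and $N_1$ is free over a model containing $NM_1$. Determined universal extensions exist by §6.

**Lemma 7.2.** *The union of a continuous chain of determined pairs with universal steps, of limit length $<\kappa^+$, is determined.*

*Proof.* Let $(M,N)$ be determined. Any weak extension $(M^*,N^*)$ embeds weakly over $N$ in any universal extension. To see this, enlarge it so that $M\lhd M^*$. Since $N\downarrow_MM^*$, (I1) maps $M^*$ onto $M_1$ over $N$. Then $N^*$ embeds in $N_1$ over $NM_1$.

A back-and-forth now shows that two such chains of the same cofinality have isomorphic unions. Insert universal steps in the chain of length $\kappa^+$ from §6. Its club of determined pairs supplies, for every cofinality $\le\kappa$, one such chain with determined union. ∎

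**Lemma 7.3.** *Let $(M,N)=\bigcup_i(M_i,N_i)$ be a union as in Lemma 7.2, and let $a$ be finite. Suppose $a\not\downarrow_NB$ for some $B\downarrow_MN$ of size $\le\kappa$. Then $a\not\downarrow_Nb$ for some finite $b\downarrow_MN$.*

*Proof.* We may assume that $B\supseteq M$ is a model. Choose conjugates $N^j$ $(j<\kappa^+)$ of $N$ over $M$, pairwise independent over $M$, inside a model $R_0\downarrow_MB$ of size $\kappa^+$. Since $R_0\downarrow_{N^j}B$, (I1) gives $a_j$ with
$$(N^j,a_j)\equiv_B(N,a),\qquad a_j\downarrow_{N^j}R_0.$$

Try to build a continuous $\lhd$-chain $(R_j)_{j\le\kappa^+}$ of size $\kappa^+$, with $a_j\subseteq R_{j+1}$ and $a_l\downarrow_{N^l}R_j$ for $l\ge j$. If $a_l\downarrow_{R_j}a_j$ for all $l>j$, we can continue: take a model dominated by $a_j$ over $R_j$, and extend it freely, independently from all the $a_l$. Limits are handled by (I3).

If the construction succeeded, (I3) would give $B\downarrow_{R_j}a_j$ for some $j$. Then $a_j\downarrow_{N^j}B$, which is false. So it stops.

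After conjugating over $M$, we therefore have models $N'\downarrow_MN$ and $R\supseteq NN'$, and a finite $a'$, such that
$$a\downarrow_NR,\qquad a'\downarrow_{N'}R,\qquad a\not\downarrow_Ra'.$$
By (I4), we may replace $R$ by a submodel of size $\kappa$, containing $NN'$, over which $aa'$ is independent from $R$.

Choose $i$ with $a\downarrow_{N_i}N$. Both $N'$ and $M_{i+1}$ are independent from $N_i$ over $M_i$, and $M_i\lhd M_{i+1}$. So some automorphism $\sigma$ over $N_i$ maps $N'$ into $M_{i+1}$.

Let $R'$, of size $\kappa$, be free over a model containing $\sigma R\cup N_{i+1}$. Choose $cc'\equiv_{\sigma R}\sigma(aa')$ with $cc'\downarrow_{\sigma R}R'$. Then $c\downarrow_{N_i}R'$, $c'\downarrow_{\sigma N'}R'$ and $c\not\downarrow_{R'}c'$. Map $R'$ onto $N$ over $N_{i+1}$. By (I1), we may also send $c$ to $a$. The image of $c'$ is the required $b$. ∎

**Lemma 7.4.** *Every pair $M\lhd N$ is determined.*

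*Proof.* Such pairs are all conjugate, so one example suffices. We try to build continuous $\lhd$-chains $M_\alpha\subseteq N_\alpha\subseteq A_\alpha$ $(\alpha<\kappa^+)$ such that:

- the pairs $(M_\alpha,N_\alpha)$ are determined, with universal steps;
- the pairs $(M_\alpha\lhd A_\alpha)$ form a $\lhd$-chain of $(n+1)$-cubes.

Start with $M_0=N_0\lhd A_0$. Lemma 7.2 handles limits. If $N_\alpha=A_\alpha$ at a limit, we are done.

Otherwise, at a limit $\alpha$, drop the subscript and pick $a\in A\setminus N$. If $a\downarrow_NB$ for all $B\downarrow_MN$ of size $\le\kappa$, put $b=a$. If not, take $b$ from Lemma 7.3. Let $N'$ be dominated by $b$ over $N$. In both cases $A\not\downarrow_NN'$.

We claim that $(M,N')$ is determined. Suppose each finite subset of $N'$ is independent from the model $M'$ over $M$. Then $N\downarrow_MM'$. By domination, it suffices to prove $b\downarrow_NM'$, which is immediate in the first case.

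In the second case, let $M''$ be dominated by $b$ over $M'$. For finite $d\subseteq N$, we have $d\downarrow_Mb$ and $db\downarrow_MM'$. So $d\downarrow_{M'}b$, and hence $d\downarrow_MM''$. As $(M,N)$ is determined, $N\downarrow_MM''$. Together with $b\downarrow_MM'$, (I4) and (I2) give $b\downarrow_NM'$. This proves the claim.

At nonlimit $\alpha$, put $N'=N_\alpha$. In either case, let $(M_{\alpha+1},N_{\alpha+1})$ be a determined universal extension of $(M_\alpha,N')$ with $N_{\alpha+1}\downarrow_{N'}A_\alpha$. Then $A_\alpha\downarrow_{M_\alpha}M_{\alpha+1}$. Let $A_{\alpha+1}$ be free over a model containing $A_\alpha N_{\alpha+1}$. By (I5), the requirements hold.

If the construction never stopped, we would have $A_\alpha\not\downarrow_{N_\alpha}N_{\alpha+1}$ at every limit, contrary to (I6). ∎

*Proof of Proposition 7.1.* Let $(M_i\lhd N_i)_{i\le\delta}$ be a continuous $\lhd$-chain of $(n+1)$-cubes of size $\kappa$. Suppose its members with $i<\delta$ are $\preceq(M'\lhd N')$, also of size $\kappa$. Embed $N'$ as a model. Then all these $n$-cubes are models, and $N_i\downarrow_{M_i}M'$ for $i<\delta$.

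Choose $M''\rhd M'$ of size $\kappa$ with $M''\downarrow_{M'}N_\delta$. For finite $s\subseteq M''$, (I3) gives $i<\delta$ with $s\downarrow_{N_i}N_\delta$. Also $s\downarrow_{M_i}N_i$, so $s\downarrow_{M_\delta}N_\delta$. Since $M_\delta\lhd M''$, Lemma 7.4 gives $M''\downarrow_{M_\delta}N_\delta$. Apply (I5). ∎

## 8. Smoothness in every cardinal

**Proposition 8.1.** *In Setting B, let $C\subseteq D$ be $n$-cubes. If $C_0\preceq D$ for every $C_0\preceq C$ of size $\chi$, then $C\preceq D$.*

*Proof.* Use induction on $\kappa=|D|$, for all $n$ at once. By shrinking $D$, we may assume $|C|=\kappa$. The case $\kappa=\chi$ is trivial, and the case $\kappa=\chi^+$ follows from Proposition 7.1. Let $\kappa>\chi^+$. Replacing $D$ by a free extension, assume $C\subseteq D^-\lhd D$.

Fix presentations. Choose $\chi$ finitary functions on $D$ such that any set $W$ closed under them has size $\ge\chi$ and cuts out subpresentations of $C$ and of $D^-\lhd D$, all of size $|W|$. If $|W|<\kappa$, induction gives $C\cap W\preceq D^-\cap W$. Hence
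$$P_W=(C\cap W\lhd D\cap W)$$
is an $(n+1)$-cube. Call a closed $W$ of size $\chi$ *stable* if $P_W\preceq P_{W'}$ for every closed $W'\supseteq W$ of size $\chi$.

Stable sets are cofinal. Otherwise there is a continuous chain $(W_\alpha)_{\alpha\le\chi^+}$ with $P_{W_\alpha}\not\preceq P_{W_{\alpha+1}}$ for all $\alpha<\chi^+$. But $P_{W_{\chi^+}}$ is a cube, so $P_{W_\alpha}\preceq P_{W_\beta}$ for all $\alpha<\beta$ in a club. By (I5) and monotonicity, $P_{W_\alpha}\preceq P_{W_{\alpha+1}}$, a contradiction.

Stable sets are also closed under unions of chains of length $<\chi^+$, by Sm$(n+1,\chi)$. So after adding $\chi$ more functions, we may assume that every closed set of size $\chi$ is stable.

Let $W\subseteq W'$ be closed, of size $<\kappa$. Any subcube of $P_W$ of size $\chi$ lies in some $P_{W_0}$, where $W_0\subseteq W$ and $W_1\subseteq W'$ have size $\chi$, $P_{W_0}\preceq P_W$, and $P_{W_0}\preceq P_{W_1}\preceq P_{W'}$. By induction, $P_W\preceq P_{W'}$.

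Thus $(C\subseteq D)$ is the union of a continuous $\preceq$-chain of $(n+1)$-cubes. Thickening gives $C[Z]\lhd D[Z]$ for some $Z$ of size $\kappa$. So $D[Z]$ is free over both $C$ and $D$. ∎

**Corollary 8.2.** *In Setting B:*

*(a) Every inclusion of $0$-cubes satisfies $\preceq$.*

*(b) Sm$(n,\kappa)$ holds for all $n$ and $\kappa$.*

*(c) For every blueprint $D$, there is an operation $\Theta$ of size $|D|$ such that $D\Theta$ is a $0$-cube.*

*Proof.* Part (a) follows from (5.4) and Proposition 8.1. For (b), intersect the chain and its upper bound with elementary submodels of size $\chi$. Then Sm$(n,\chi)$ verifies the hypothesis of Proposition 8.1.

For (c), the case $|D|=\chi$ follows from (2.1) and enrichment. Otherwise write $D$ as the union of a continuous chain of smaller blueprints $D_\alpha$. By induction and (a), we can choose increasing operations $\Theta_\alpha$ such that the $D_\alpha\Theta_\alpha$ form a continuous $\lhd$-chain. Take the union. ∎

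**Proposition 8.3.** *In Setting M, Sm$(n,\kappa)$ holds for all $n$ and $\kappa$.*

*Proof.* Use induction on the length $\delta$ of the chain, for all $n$ and all sizes. We may assume $M_i\lhd N$ for $i<\delta$.

We first enlarge the whole configuration once. Construct a continuous $\lhd$-chain of $(n+1)$-cubes $P_i=(M_i\lhd M'_i)$. Alongside it, construct an increasing chain of $(n+1)$-cubes $R_i$ of size $|N|$, with $P_i\lhd R_i$ for $i<\delta$. Start with $R_0=(N\lhd N_0)$, for any free extension $N_0$ of the same size.

At a successor, keep $R_i$. By Lemma 5.3(a), the square $P_i\lhd R_i$ has a presentation adapted to the intermediate cube $M_{i+1}$, and this supplies $P_{i+1}$. At a limit $i<\delta$, the induction hypothesis gives $P_i\preceq\bigcup_{k<i}R_k$. Let $R_i$ be a free extension of that union.

Let $N'$ be the top of $\bigcup_{i<\delta}R_i$. Then $M_\delta\lhd M'_\delta$, and for $i<\delta$ the squares
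$$(M_i;M_{i+1},M'_i;M'_{i+1})\quad\text{and}\quad(M_i;N,M'_i;N')$$
are free. By Lemma 5.3(b), we can repeat this enlargement $h(|N|)$ times. We obtain a configuration $(\hat M_i),\hat N$ of the original kind, all of size $h(|N|)$, with $M_\delta\lhd\hat M_\delta$ and $N\lhd\hat N$.

Stretch it over $N$, including all its presentations and bijections between the large cells, and enrich. The result is a configuration $(M_i^*),N^*$ in Setting B. By Corollary 8.2(b), some $P^*$ is free over both $M_\delta^*$ and $N^*$. Then $P^*(\omega)$ is free over both $M_\delta$ and $N$. ∎

**Corollary 8.4.** *If $M\le_KN$ are free models, then $M\preceq N$.*

*Proof.* First let both have size $\mu$, and let $a\subseteq M$ be small. Stretch the pair and its presentations over the generators of $a$, and enrich. We obtain $0$-cubes $S\subseteq S'$ in Setting B. By Corollary 8.2(a) they have a common free extension $P$. Moving generators gives
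$$(M,a)\cong(S(\mu),a)\cong(P(\mu),a)\cong(S'(\mu),a)\cong(N,a).$$

Now take $M'\rhd M$ of size $\mu$. Lemma 5.2 applies to the $1$-cube $M\lhd M'$, with source $N$ and $f=\mathrm{id}_M$. Apply it along an $\omega$-chain of small $K$-submodels with union $N$. This gives a $K$-embedding $N\to M'$ over $M$. By Lemma 5.3(d), $M\preceq N$.

If only $M$ has size $\mu$, first put it inside some $N_0\lhd N$ of size $\mu$. If $M$ is larger, write it as the union of a continuous $\lhd$-chain of smaller free models, and use induction and Proposition 8.3. ∎

## 9. Large models contain free models

We now use §6 in Setting M, with $n=0$ and $\mathfrak C$ as large as needed. By Corollary 8.4, the models in the sense of §6 are exactly the smaller free $K$-submodels of $\mathfrak C$. In this section the letter $L$ denotes such a model.

For an element $b$, let $p_{b/L}$ be the global type that assigns to each set $C$ the type over $C$ of any $b'\equiv_Lb$ with $b'\downarrow_LC$. We say that it is *based on* $L$. It is already based on some $L_0\lhd L$ of size $\mu$. Under the conditions of (I2), $b\downarrow_LL'$ if and only if $p_{b/L}=p_{b/L'}$.

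Put $p'<p$ if $p=p_{b/L}\ne p_{b/L'}=p'$ for some $b$ and some $L\lhd L'$ of size $\mu$. Two pairs $(L,b)$ of size $\mu$ with the same global type are conjugate. Indeed, by moving generators, both are conjugate to the corresponding pair over a common free extension. So an infinite descending sequence would give one element forking along a whole $\lhd$-chain, contrary to (I3).

Let $U(b/L)$ be the rank of $p_{b/L}$ for this well-founded relation. It takes at most $\chi$ values, since it depends only on the term of $b$ and on which of its arguments lie in $L$. If $L\subseteq L'$, $|L'|>\mu$ and $b\not\downarrow_LL'$, then $U(b/L')<U(b/L)$. For an arbitrary set $A$, define
$$R(b/A)=\sup\{U(b/L)+1:A\subseteq L\}.$$
This is invariant, and it does not increase when $A$ grows.

**Lemma 9.1.** *Let $\kappa\ge\mu$, and let $N\le_K\mathfrak C$ have size $\Lambda=H_{\kappa^+}$. Let $A\subseteq N$ have size $<\Lambda$, and let $B\subseteq\mathfrak C$ have size $\le\kappa$. There are an automorphism $\sigma$ over $A$ and a set $A'$ of size $<\Lambda$, with $A\subseteq A'\subseteq N$, such that each $b\in B$ satisfies*
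$$\sigma b\in A'\quad\text{or}\quad R(\sigma b/A')<R(b/A).$$

*Proof.* Since $\operatorname{cf}\Lambda=\kappa^+$, we can choose $A_0\subseteq N$ of size $<\Lambda$, containing $A\cup(B\cap N)$, that minimizes $R(b/A_0s)$ simultaneously for all $b\in B$ and all finite $s\subseteq B$. Let $\theta=|A_0|+\kappa^+$. Choose $A_1\le_KN$ of size $h(\theta)<\Lambda$, containing $A_0$.

For each $b$, each $s$, and each value of $U(b/L)$ with $L\supseteq A_1s$, choose one such $L$ and a presentation of $L\lhd\mathfrak C$. Call these at most $\kappa$ models *chosen*.

Fix a presentation $\mathfrak C=F(\Omega)$. Take an elementary submodel $\mathfrak B$ of a large $H(\xi)$, of size $\theta$, containing all these data and with $\theta\cup A_0\cup B\subseteq\mathfrak B$. Then $M=\mathfrak C\cap\mathfrak B=F(\Omega\cap\mathfrak B)$ is a free model.

Stretch $\mathfrak C$, $A_1$ and all these presentations over $M$, along $A_1$. By Corollary 8.2(c), we can evaluate at an order of size $\theta^+$ for which the resulting copy $A^*$ of $A_1$ is free. Embed the result in $\mathfrak C$ over $M$.

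Each chosen $L$ becomes a model $L^*\supseteq A^*$. For $b\in B$, the presentations show that
$$p_{b/L^*}=p_{b/L\cap\mathfrak B}=p_{b/L}.$$
Also $A_0\subseteq A^*$ and $B\cap A^*\subseteq A_0$. We draw two consequences.

*(i) If $b\in B$, $s\subseteq B$ is finite and $b\not\downarrow_{A^*}s$, then $R(b/A_0s)<R(b/A)$.*

Every chosen $L\supseteq A_1s$ has $U(b/L)=U(b/L^*)<U(b/A^*)$. Hence
$$R(b/A_0s)=R(b/A_1s)\le U(b/A^*)<R(b/A).$$

*(ii) For $b\in B\setminus A^*$, the type $p_b=p_{b/A^*}$ is based on $M$. Moreover, $N$ contains $\theta^+$ realizations of $p_b$ over $M$ whose sets of generators outside $M$ are pairwise disjoint.*

Since $U(b/A^*)<R(b/A_0)=R(b/A_1)$, some chosen $L$ has $U(b/L)\ge U(b/A^*)$. Then $b\downarrow_{A^*}L^*$. So $p_b=p_{b/L}$, which is based on $M$.

As $|A^*|>|M|$, moving generators gives an element of $A^*\setminus M$ that realizes $p_b$ over $M$. Finite pieces of the stretch embed in the original structure. So $A_1$ contains an element $t(\bar u)$ with the same term and the same arguments from $M$, and with its other arguments outside $M$. Every element of this form has the same type over $M$.

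Consider the elements of $N$ with this term and these fixed arguments. Take in $\mathfrak B$ a maximal family of them whose remaining arguments are pairwise disjoint. If it had size $\le\theta$, it would be contained in $\mathfrak B$, and $t(\bar u)$ would contradict maximality. Discarding the at most $\theta$ members whose remaining arguments meet $\mathfrak B$ proves (ii).

Let $J\subseteq B\setminus A^*$ be a maximal independent set over $A^*$. By (ii), there is a corresponding set $J'\subseteq N$ of realizations of the types $p_b$ $(b\in J)$ that is independent over $M$.

Take $J''\equiv_{A^*}J$ with $J''\downarrow_{A^*}M$. By (I4) and (ii), $J''$ is also independent over $M$, with the same types. Lemma 6.2 gives $J''\equiv_MJ'$, and so $J\equiv_{A_0}J'$.

Let $\sigma$ witness this, and put $A'=A_0\cup J'$. If $b\in B$ lies in $A^*\cup J$, then $\sigma b\in A'$. Every other $b\in B$ satisfies the hypothesis of (i) for some $s\subseteq J$, by maximality. ∎

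**Proposition 9.2.** *Let $\kappa\ge\mu$, and let $N\in K$ have size $\ge H_{\kappa^++1}$. Every subset of $N$ of size $\kappa$ lies in a free $K$-submodel of size $\kappa$.*

*Proof.* Choose a $K$-submodel of size $\Lambda=H_{\kappa^+}$ containing the subset. By stretching $N$ over it and applying Corollary 8.2(c), we embed it in a free model. So we may assume that $N\le_K\mathfrak C$ and $|N|=\Lambda$.

We construct free models $P_k$ of size $\kappa$, increasing $K$-submodels $N_k$ of $N$ with $N_k\le_KP_k$, and increasing sets $A_k$ of size $<\Lambda$ with $N_k\subseteq A_k\subseteq N$. Let $N_0$ contain the given subset.

At stage $k$, apply Lemma 9.1 to $A_k$ and $P_k$, obtaining $\sigma_k$ and $A'$. Choose $N_{k+1}\le_KN$ of size $\kappa$ containing $N\cap\sigma_kP_k$. Put $A_{k+1}=A'\cup N_{k+1}$, and choose $P_{k+1}\rhd\sigma_kP_k$ containing $N_{k+1}$.

The direct limit $P$ of the $P_k$ along the $\sigma_k$ is free. Since $\sigma_k$ fixes $N_k$, the model $\bigcup N_k$ embeds in $P$. The rank of an element drops at each stage until the element enters $N$. So the embedding is onto. ∎

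**Corollary 9.3.** *$K$ is categorical in every $\Lambda>\mu$ of cofinality $\omega$ such that $H_{\kappa^++1}<\Lambda$ for all $\kappa<\Lambda$. Such cardinals form a proper class.*

*Proof.* By Proposition 9.2, a model of size $\Lambda$ is the union of an $\omega$-chain of free models of strictly increasing sizes. By Corollary 8.4 and Lemma 5.3(c), this is a $\lhd$-chain. So the union is free. ∎

## 10. Proof of the theorem

Choose $b\notin L_0$, with $L_0$ free of size $\mu$, so that $U(b/L_0)$ is least. Let $q$ be the type of $b$ over $L_0$. By Corollary 8.4, whether an element realizes $q$ does not depend on the free model in which this is computed.

Let $M\supseteq L_0$ be free, of size $>\mu$. By minimality, every realization $c\notin M$ of $q$ satisfies $c\downarrow_{L_0}M$. So all such $c$ have the same type over $M$, and:

**(∗)** If $J$ is a maximal set of realizations of $q$ in $P\setminus M$ that is independent over $M$, then any free model containing $M\cup J$ contains every realization of $q$ in $P$.

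**Lemma 10.1.** *Suppose $L_0\le_KM\le_KP$, where $P$ is free and $|M|\ge H_{\omega+1}$. If every realization of $q$ in $P$ lies in $M$, then $M=P$.*

*Proof.* By Corollary 9.3 and Fact 1.1, $K$ is categorical in $\Lambda$ and $\Lambda^+$ for some $\Lambda>\mu$.

Suppose $M\ne P$. In a presentation of $L_0\lhd P$, whether an element realizes $q$ depends only on its term and its arguments from $L_0$. Stretch the pair over $L_0$, along $M$, and evaluate at $\Lambda$. This gives a proper pair of size $\Lambda$ with no new realization of $q$.

All members of $K$ of size $\Lambda$ that extend $L_0$ are free, and hence are isomorphic over $L_0$. So we can iterate this pair continuously $\Lambda^+$ times. The union has size $\Lambda^+$ and has only $\Lambda$ realizations of $q$. But it is free by categoricity, so it has $\Lambda^+$ realizations, a contradiction. ∎

Say that $N\in K$ is *$\kappa$-covered* if each subset of size $\kappa$ lies in a free $K$-submodel of size $\kappa$.

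**Lemma 10.2.** *If $|N|\ge\kappa\ge H_{\omega+1}$ and $N$ is $\kappa$-covered, then $N$ is free.*

*Proof.* We may assume $|N|>\kappa$. We first show that every free $M\le_KN$ of size $\kappa$ has a free extension of size $\kappa$ inside $N$. Identify $L_0$ with a submodel of $M$.

Let $M'$ be free of size $\kappa$, with $M\le_KM'\le_KN$. By the covering property, there is a strictly increasing sequence of length $\kappa+1$ of free submodels of $N$ of size $\kappa$, starting at $M'$. By Lemma 10.1, each successor step adds a realization of $q$. So its last member contains $\kappa$ realizations that are independent over $M'$.

We now build increasing free models $M_k\le_KN$ and a $\lhd$-chain of models $P_k$ in $\mathfrak C$, all of size $\kappa$, together with increasing $K$-embeddings $e_k:M_k\to P_k$. Start with $M_0=M$ and $e_0M\lhd P_0$.

At stage $k$, choose $M_{k+1}$ to contain $\kappa$ realizations of $q$ independent over $M_k$. Let $J$ be a maximal set of realizations in $P_k\setminus e_kM_k$ that is independent over $e_kM_k$. By Lemma 6.2, we can extend $e_k$ to $e_{k+1}:M_{k+1}\to\mathfrak C$ with $J$ in its range. By (∗), the range contains every realization of $q$ in $P_k$. Choose $P_{k+1}\rhd P_k$ containing this range.

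By Lemma 10.1, $\bigcup e_k$ maps $\bigcup M_k$ onto $\bigcup P_k$. So $M\lhd\bigcup M_k\le_KN$, as required.

It follows by induction that $N$ is $\kappa'$-covered for each $\kappa'\in[\kappa,|N|]$. Given a subset of size $\kappa'>\kappa$, build a continuous $\lhd$-chain of smaller free submodels. At each step, cover the next element by a free model of the current size, and then take a free extension of that model inside $N$. The union is free. Taking $\kappa'=|N|$ finishes the proof. ∎

*Proof of the Theorem.* Free models of equal size are isomorphic, and they exist in every size $\ge\mu$.

(a) Put $\kappa=H_{\omega+1}$. Then $H_{\kappa^++1}\le H_{H_{\omega+2}}$. By Proposition 9.2, every model of size $\ge H_{H_{\omega+2}}$ is $\kappa$-covered. By Lemma 10.2, it is free.

(b) Every model of size $\lambda$ is isomorphic to $F(\lambda)$. So every larger model is $\lambda$-covered, and Lemma 10.2 applies.

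(c) All models in these ranges are free. If $M\le_KN_1,N_2$ are free, then $M\preceq N_1,N_2$ by Corollary 8.4. By Lemma 5.3, both $N_i$ embed over $M$ in any sufficiently large free extension of $M$. ∎
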